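# Mass generation in the massless sine-Gordon model for all β² < 8π

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the massless sine-Gordon model on the whole plane for every $0<\beta^2<8\pi$ and every positive coupling. We prove that it is a non-Gaussian relativistic quantum field theory with a mass gap. On the lattice we prove exponential clustering at every activity $z>0$, with correlation length of the predicted order $z^{-1/(2-\beta^2/4\pi)}$ as $z\to0$. The proof does not use integrability.

## 1. Introduction

Fix $0<\beta^2<8\pi$ and put
$$b=2\pi/\beta,\qquad \Delta=\beta^2/4\pi,\qquad \alpha=2-\Delta>0 .$$
The lattice sine-Gordon model with activity $z>0$ has weight
$$\exp\Big(-\tfrac12\sum_{x\sim y}(\phi_x-\phi_y)^2+z\sum_x\cos\beta\phi_x\Big).\tag{1.1}$$
There is no mass term, so the weight is invariant under $\phi\mapsto\phi+b$. On a finite connected graph it defines a probability measure $\mathbb P$ on fields modulo this shift. We use the representative whose spatial mean $\bar\phi$ lies in $(-b/2,b/2]$.

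The *mass gap* of a random field on $\mathbb Z^2$ or $\mathbb R^2$ is the supremum of those $m$ for which
$$|\operatorname{Cov}(F,F')|\le e^{-mr}\sqrt{\operatorname{Var}F\,\operatorname{Var}F'}\tag{1.2}$$
whenever $r>0$ and $F,F'\in L^2$ depend on the field in $\{x_1\le0\}$ and $\{x_1\ge r\}$ respectively. For a reflection positive field, this is the gap of the Hamiltonian on the whole complement of the vacuum.

**Theorem A.** For every $z>0$, the measures $\mathbb P$ on the tori $(\mathbb Z/2^k\mathbb Z)^2$ converge to a measure $\nu_z$ with mass gap $m(z)>0$. There are $c,C>0$, depending only on $\beta$, such that for all small $z$
$$c\,z^{1/\alpha}\le m(z)\le C\,z^{1/\alpha}.$$

**Theorem B.** Let $\zeta>0$, and place $\nu_z$ with $z=\zeta\varepsilon^\alpha$ on $\varepsilon\mathbb Z^2$. As $\varepsilon\to0$, the field converges in law in $\mathcal S'(\mathbb R^2)$. The limit is Euclidean invariant, reflection positive and non-Gaussian, and it satisfies $\mathbb Ee^{\phi(f)}\le C$ for $\|f\|_{H^{-1}}\le c$. Its mass gap is $m_\beta\,\zeta^{1/\alpha}$, with $0<m_\beta<\infty$.

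The exponential bound gives $|\mathbb E\prod_{i\le n}\phi(f_i)|\le C^nn!\prod_i\|f_i\|_{H^{-1}}$. The Osterwalder–Schrader theorem [OS] therefore yields a Wightman theory with a unique vacuum and a mass gap.

The charge correlation of the Coulomb gas dual to (1.1) is $-z^2\nu_z(\sin\beta\phi_x\sin\beta\phi_y)$ for $x\ne y$. So Theorem A also gives Debye screening at every activity. For $\beta^2>8\pi$ and small $z$, screening fails [MK].

**Previous results.** The ultraviolet problem in finite volume is solved for all $\beta^2<8\pi$ by Pelaič [Pe] and by Bonnefont, Rajamäki and Vargas [BRV], whose threshold $4$ is our $8\pi$. Radu [Ra] proves log-Sobolev inequalities in this range for the model with a bare mass. With a bare mass and small coupling, Gubinelli and Meyer [GM] verify the axioms for $\beta^2<6\pi$.

Without a bare mass, Fröhlich and Park [FP] obtained infinite-volume limits for $\beta^2<4\pi$ by correlation inequalities, but no gap. Mass generation was known for small $\beta$ (Yang [Ya]) and at the free fermion point $\beta^2=4\pi$ (Bauerschmidt and Webb [BW]). The general case is described as open in [BMW].

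A recent preprint of Bhattacharya [Bh] obtains a gap in the marginal limit, where $\beta^2\to8\pi$ as $z\to0$. The length scale there is exponential in $1/z$, so it gives no control at the scale $z^{-1/\alpha}$ of the subcritical theories. For related results on integer-valued heights and their duals, see [La, DL, OA].

We do not compute $m_\beta$ or the particle spectrum. We also do not compare the lattice regularization with the smooth cutoffs of [BRV].

**Outline.** Section 3 controls short distances, uniformly in the external field. Section 4 is the main infrared step. At each scale, either the effective activity doubles, because $\Delta<2$, or charges are present and lower the effective temperature by a definite amount. This gives localization at the scale $z^{-1/\alpha}$ (Section 5).

Localization alone does not give a gap. Section 6 uses a sharp-threshold argument to show that two distant columns of a torus are nearly independent. Section 7 turns this into a gap. Section 8 removes the cutoff.

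## 2. Tools

We work on a square box with free boundary, or a torus of aspect ratio at most $2$, in $\varepsilon\mathbb Z^2$ with $\varepsilon\le1$. Call it $\Lambda$. We take $z=\zeta\varepsilon^\alpha$, with $\zeta$ in a fixed compact subset of $(0,\infty)$. Constants depend only on $\beta$ and this set, and all estimates are uniform in $\varepsilon$. In Sections 4–7, $\varepsilon$ is a power of $1/2$, which still covers every $z$.

Write $\int=\varepsilon^2\sum$ and $\phi(f)=(\phi,f)=\int\phi f$. Kernels, norms and field derivatives refer to this integral. Let $A$ be minus the lattice Laplacian, and let $\|f\|_{-1}^2=(f,(A+1)^{-1}f)$.

### Ginibre inequalities

Consider a weight $\exp(-Q+\sum_iz_i\cos l_i)$ on $\mathbb R^n$, where $Q\ge0$ is a quadratic form, $z_i\ge0$, and the $l_i$ are linear. If $Q$ is degenerate, we work modulo a lattice of periods. For a linear form $f$ put $\hat\mu(f)=\langle\cos f\rangle$.

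**Lemma 1** ([Gi, FP]; for the last inequality compare [RS]). Whenever the expressions are defined:

(a) $\hat\mu(f)$ is nonnegative and increases with $Q$ and the $z_i$, while $\langle e^f\rangle$ and $\langle f^2\rangle$ decrease. Also $\operatorname{Cov}(f^2,\cos g)\le0$.

(b) $\hat\mu(f+g)+\hat\mu(f-g)\ge2\hat\mu(f)\hat\mu(g)$, and $\hat\mu(f+g)\ge\hat\mu(f)^2\hat\mu(g)^2$.

*Proof.* By adding a small mass and then removing it, we may assume $Q>0$. Expanding in the $z_i$ gives $\hat\mu\ge0$.

Write two independent copies as $u\pm v$. Their weight is
$$\exp\Big(-2Q(u)-2Q(v)+2\sum_iz_i\cos l_i(u)\cos l_i(v)\Big).$$
Hence $\mathbb E[\Theta(u)\Theta(v)]\ge0$ for every real $\Theta$. For each of $-\cos f$, $\cosh f$ and $f^2$, the difference between the two copies has the form $\Theta(u)\Theta(v)$. Any two such functions are therefore nonnegatively correlated. This gives (a) and the first part of (b).

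Cauchy–Schwarz for this form, with $\Theta=\cos(f\pm g)$, gives $\hat\mu(f)^2\hat\mu(g)^2\le\hat\mu(f+g)\hat\mu(f-g)$. ∎

Conditioning on $l=0$ or on $\cos l=1$ is a limit of increasing $Q$ or some $z_i$, so (a) applies to it. We call comparison with $z=0$ *Gaussian domination*.

### Noisy observations

For a function $\tau\ge0$, $\tau\not\equiv0$, let $\mu_{\tau,h}$ be the probability measure on $\mathbb R^\Lambda$ with weight (1.1) times $\exp(\phi(h)-\frac12\int\tau\phi^2)$. Let $W_\tau(h)$ be its log partition function. Put
$$a=\nabla W,\qquad G=\nabla^2W,\qquad I^F(x)=\operatorname{Cov}(F,\phi_x).$$
Thus $a$ is the mean and $G$ is the covariance.

To *observe with precision* $\tau'$ means to reveal $Y=\tau'\phi+\sqrt{\tau'}\,(\text{white noise})$. The posterior is $\mu_{\tau+\tau',h+Y}$, and $Y$ has density proportional to
$$\exp\Big(-\int Y^2/2\tau'+W_{\tau+\tau'}(h+Y)\Big).\tag{2.1}$$
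Raising $\tau$ continuously is stochastic localization [El, BBD]. With $B$ a cylindrical Brownian motion,
$$\begin{gathered}dh=\dot\tau a\,dt+\sqrt{\dot\tau}\,dB,\qquad d\mu(F)=(I^F,\sqrt{\dot\tau}\,dB),\\ d\operatorname{Cov}(F,F')=-(I^F,\dot\tau I^{F'})\,dt+\text{martingale}.\end{gathered}\tag{2.2}$$

The FKG inequality [FKG] holds for $\mu_{\tau,h}$, so $G\ge0$. It therefore holds for (2.1) as well, even with some coordinates fixed. We use the following consequence: if $|\nabla F|\le f$ and $F'$ is increasing, then $|\operatorname{Cov}(F,F')|\le\operatorname{Cov}(\phi(f),F')$.

We can also observe $\mathbb P$ itself with constant precision $t$. Modulo $h\mapsto h+tb$, the observation has the even density
$$p_t(h)\propto\exp(-\|h\|^2/2t+W_t(h)).$$
We call a function of $h$ *periodic* if it is invariant under this shift.

## 3. Short distances

The estimate of this section is close to that of [Ra] and rests on the same two mechanisms. Neutral terms have zero row sums, and charged terms are damped by oscillation. We prove the form that we need.

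Put $\Gamma_t=(A+t)^{-1}$ and $\kappa_t=t^{-\alpha/2}$. Call $t$ *admissible* if $1\le t\le\varepsilon^{-2}$ and the sides of $\Lambda$ are at least $t^{-1/2}$. The standard Green function bounds and the method of images give, for some $\gamma>0$ and with $d=|x-y|+\varepsilon$,
$$0\le\Gamma_t(x,y)\le C\big(1+\log_+\tfrac1{\sqrt td}\big)e^{-2\gamma\sqrt td},\qquad|\nabla_y\Gamma_t(x,y)|\le Cd^{-1}e^{-2\gamma\sqrt td}.\tag{3.1}$$
They also give
$$z_t(x):=\zeta\varepsilon^{-\Delta}e^{-\beta^2\Gamma_t(x,x)/2}\le Ct\kappa_t,$$
with a matching lower bound at distance at least $t^{-1/2}/4$ from the boundary.

For the measure $\mu_{t,h}$ define
$$w_t=z_te^{i\beta a_t},\qquad\tilde a_t=a_t-\Gamma_th,\qquad\hat a_t=\tilde a_t+\beta\Gamma_t\operatorname{Im}w_t,$$
$$E_t=G_t-\Gamma_t,\qquad R_t=E_t+\beta^2\Gamma_t(\operatorname{Re}w_t)\Gamma_t .$$
The functions $\tilde a_t$ and $\hat a_t$ are odd and periodic in $h$, and
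$$\nabla\tilde a_t=E_t,\qquad\nabla\hat a_t=R_t+\beta^2\Gamma_t(\operatorname{Re}w_t)E_t.\tag{3.2}$$
Let $\omega(u)=(1+u)^{-3}e^{-\gamma u}$, and for a kernel $M$ put
$$[M]_t=\sup_{h,x,y}|M(x,y)|/\omega(\sqrt t|x-y|).$$
Then $[MM']_t\le Ct^{-1}[M]_t[M']_t$, $[\Gamma_tM]_t\le Ct^{-1}[M]_t$ and $[\Gamma_t^2]_t\le C/t$.

**Proposition 2.** There is $T$ such that, for admissible $t\ge T$,
$$[E_t]_t\le C\kappa_t,\qquad[R_t]_t+[\nabla\hat a_t]_t\le C\kappa_t^2 .$$

Write $\mathbb E_s$ for expectation along (2.2) with $\tau=t$, given $h_s$.

**Lemma 3.** Let $t$ and $s=t/K^2$ be admissible, with $K$ large, and let $\log^2K\le\lambda\le K^{\alpha/10}$.

(a) Suppose $[E_t]_t\le K^{-10}$. Let $g(h_t)$ be periodic, with $|\nabla g(y)|\le\rho\,\omega(\sqrt t|x-y|)$ for some $x$. Put $\dot g=t\int\nabla g$. Then
$$|\mathbb E_s\dot g|\le K^{-\Delta+\alpha/4}\,\mathbb E_s|\dot g|+\rho e^{-c\lambda}.$$

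(b) Let $M$ be a symmetric kernel with values in a normed space. Suppose $[M]_t\le\rho$, $t\int|M(x,y)|dy\le\rho_1$ and $t|\int M(x,y)dy|\le\rho_0$. Then
$$[t^2\Gamma_sM\Gamma_s]_s\le C(K^2\rho_0+\lambda^4\rho_1)+\rho e^{-c\lambda}.$$

*Proof.* (a) Let
$$\chi(y)=\min\Big\{1,\frac{\log_+(s^{-1/2}/|x-y|)}{(1-\alpha/10)\log K}\Big\}.$$
It equals $1$ when $\sqrt t|x-y|\le\lambda$. Write $h_t=h^\perp+ut\chi$ with $h^\perp\perp\chi$, and condition on $h^\perp$. By (2.1), the density $p$ of $u$ satisfies
$$-(\log p)''=q-t^2(\chi,E_t\chi),\qquad q=\frac{t^2}{t-s}\Big(\chi,\frac{A+s}{A+t}\chi\Big).$$
As $K\to\infty$,
$$cK^{-2}\le q\le\frac t{t-s}(\chi,(A+s)\chi)\le\frac{2\pi+o(1)}{(1-\alpha/10)\log K}.$$
Hence $-(\log p)''=q(1+O(K^{-6}))$. Compare $p$ with the Gaussian of precision $q$ centred at its mode $u_0$. The density of $u$ modulo $b$ differs from $1/b$ by at most $\eta=C(e^{-\beta^2/2q}+K^{-6})$. Also $p\ge c\sqrt q$ on $I=[u_0,u_0+b]$.

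Put $g_0(u)=g(h^\perp+ut\chi)$ and $\rho'=\rho e^{-\gamma\lambda}$. Then $g_0'=\dot g+O(\rho')$ and $g_0(u+b)-g_0(u)=O(\rho')$. Let $g_1$ be the continuous $b$-periodic function that differs from $g_0$ on $I$ by a multiple of $u-u_0$. Since $|g_0-g_1|\le C\rho'(1+|u-u_0|)$, integration by parts gives $\int p\,(g_0-g_1)'=O(\rho')$. Since $g_1'$ has mean zero,
$$\Big|\int pg_1'\Big|\le\eta\int_I|g_1'|\le C\eta q^{-1/2}\int p|\dot g|+O(\rho').$$
Finally, $C\eta q^{-1/2}\le K^{-\Delta+\alpha/4}$.

(b) Rescale so that $t=1$. With $f=\Gamma_s(x,\cdot)$ and $g=\Gamma_s(y,\cdot)$, symmetry gives
$$(f,Mg)=\int f_ug_u\Big(\int M(u,v)dv\Big)du-\tfrac12\iint M(u,v)(f_u-f_v)(g_u-g_v).$$
The first term contributes $CK^2\rho_0$. For the second, by Cauchy–Schwarz it suffices to bound
$$\iint|M(u,v)|\,(f_u-f_v)^2e^{3\gamma|x-u|/K}.$$
The pairs with $|u-v|>\lambda$ give at most $CK^2\rho e^{-\gamma\lambda/4}$. For the other pairs, use the gradient bound in (3.1) if $|u-x|\ge2\lambda$, and the first bound otherwise. They give at most $C\rho_1\lambda^2\log^2K$. ∎

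*Proof of Proposition 2.* Let $P_{s,r}=\Gamma_s\Gamma_r^{-1}=1+(r-s)\Gamma_s$. By (2.2) and Itô's formula, up to martingales,
$$d(P_{s,r}E_rP_{s,r})=-P_{s,r}E_r^2P_{s,r}\,dr,\qquad dw_r(x)=-\tfrac{\beta^2}2w_r(x)\,(G_r^2-\Gamma_r^2)(x,x)\,dr.\tag{3.3}$$
For fixed $\Lambda$ these kernels are bounded uniformly in $h$, which justifies the continuity arguments below.

*The case $t=\varepsilon^{-2}$.* Use lattice units, so that this scale is $t=1$ and $z$ is small. The kernel $H_r=\Gamma_r^{-1}E_r\Gamma_r^{-1}$ is the Hessian at $\varphi=\Gamma_rh$ of
$$\log\mathbb E\exp\Big(z\sum\cos\beta\big(\varphi+N(0,\Gamma_r)\big)\Big).$$
So $H_r+\beta^2\operatorname{Re}w_r\to0$ uniformly as $r\to\infty$. The drift of $H_r$ is $-H_r\Gamma_r^2H_r$, and $[\Gamma_r]_1\le C/r$ for $r\ge1$. A continuity argument gives $[H_r]_1\le Cz$. The drift of $H_r+\beta^2\operatorname{Re}w_r$ is then $O(z^2r^{-2})$. Hence $[R_1]_1\le Cz^2$.

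*Induction.* Fix a large $K$. Suppose $[R_t]_t\le D\kappa_t^2$, with $D\kappa_t\le1$ and $\kappa_t$ small in terms of $K$. Then $[E_t]_t\le C\kappa_t$, with $C$ independent of $D$. By (3.3) and continuity, $[E_r]_r\le K^C\kappa_t$ for admissible $r\in[t/K^2,t]$. For such $r$, (3.3) then gives
$$[R_r-P_{r,t}(\mathbb E_rR_t)P_{r,t}]_r\le K^C\kappa_t^2.\tag{3.4}$$

Take $s=t/K^2$, $M=\mathbb E_sR_t$ and $\lambda=\log^2K$. Lemma 3(a) for $g=\hat a_t(x)$, together with (3.2), allows
$$\rho_0=CK^{-\Delta+\alpha/4}[R_t]_t+C\kappa_t^2 .$$
By (3.1), the kernels $M$, $t\Gamma_sM$ and $tM\Gamma_s$ have $[\cdot]_s$-norm at most $C[R_t]_t\log K$. Lemma 3(b) bounds the remaining term of $P_{s,t}MP_{s,t}$. Thus
$$[R_s]_s\le(K^{3\alpha/2}D+K^C)\kappa_t^2 .$$
Since $\kappa_s^2=K^{2\alpha}\kappa_t^2$, the induction closes if we choose $K$, then $D$, then $T$ large. Intermediate scales follow from (3.4). ∎

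**Corollary 4.** After enlarging $T$, for admissible $t\ge T$ we have $\operatorname{Var}_{p_t}F\le C't\,\mathbb E\|\nabla F\|^2$. Here $C'$ depends only on an upper bound for $t|\Lambda|$.

*Proof.* The function $W_t-\frac12(h,\Gamma_th)$ is periodic. It differs from its average over constant shifts by $O(t|\Lambda|)$. The Hessian $E^0$ of that average has zero row sums, so
$$|(f,E^0f)|\le C\kappa_t\iint\omega(\sqrt t|x-y|)(f_x-f_y)^2\le C\kappa_t\,(f,(t^{-1}-\Gamma_t)f).$$
For the last step, split $f$ spectrally at $A=t$. So $p_t$ is a bounded perturbation of the product of a uniform measure on a circle and a uniformly log-concave measure. Apply the Brascamp–Lieb inequality [BL]. ∎

## 4. A large free box sits in one well

In this section lengths are counted in lattice steps and are powers of two. In an $\ell\times\ell$ box, let $X_1,\dots,X_4$ be the averages of $\phi$ over the right, left, top and bottom sides. Let $\bar X$ be their mean, and let $X_0$ be the average over the box.

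Say that $q\in\mathbb R^4$ has *charge* $n\in\mathbb Z$ if $\sum q_i=n\beta$. For such $q$ put $\Psi(q)=\langle\cos q\cdot X\rangle$. Define
$$\sigma(\ell)=\langle(X_1-X_2)^2\rangle+\ell^{-1},\qquad v(\ell)=\langle(X_1-X_0)^2\rangle,$$
$$\psi(\ell)=\langle\cos\beta\bar X\rangle,\qquad\eta(\ell)=\sup_{q\text{ of nonzero charge}}e^{-|q|}\Psi(q).$$
Think of $\sigma$ as the effective temperature and $\psi$ as the effective activity.

For $z=0$, the variance of $\sum_ej_e\nabla_e\phi$ is at most $\sum j_e^2$. Take $j$ to vary linearly along rows and columns. Gaussian domination then shows that the $X_i-X_0$ are uniformly sub-Gaussian, that $\sigma,v\le1$, and that
$$\Psi(q)\ge e^{-|q|^2/4}\quad\text{for $q$ of charge }0.\tag{4.1}$$

**Proposition 5.** For every $\delta>0$ there is $\ell\asymp_\delta1/\varepsilon$ with $\sigma(\ell)+v(\ell)+1-\psi(\ell)\le\delta$. Moreover, $\sigma$ is nonincreasing.

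*Proof.* Cut a box of side $K\ell$ into $K^2$ boxes $B$. For adjacent boxes $e=(B,B')$, let $X_{B,e}$ and $X_{B',e}$ be the averages over the facing sides. Replace the energy of the $\ell$ edges between them by $\frac J2(X_{B',e}-X_{B,e})^2$, where $J\le\ell$. This *spring model* has a smaller quadratic form than the true one.

Let $\pi$ be the law of independent boxes together with independent $S_e\sim N(0,1/J)$. Put $\Omega_e=S_e+X_{B,e}-X_{B',e}$. The spring model is $\pi$ conditioned on all $\cos\beta\Omega_e=1$ and on $\Omega$ being curl-free. So Lemma 1 compares the true model with the spring model, and the spring model with $\pi$.

For a flow $j$ on the grid of boxes, let $q_B$ be its outflow through the four sides of $B$. If every $q_B$ has integer charge, put
$$g_j=\sum_{e\text{ inner}}j_eS_e+\sum_Bq_B\cdot X_B,\qquad\hat\pi(g_j)=\prod_{e\text{ inner}}e^{-j_e^2/2J}\prod_B\Psi(q_B).$$
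Let $\mathcal J_0$ be the set of such flows with no flux through the outer boundary. Let $\mathcal J_1$ be the set with flux $\beta/4K$ through each of the $4K$ outer sides. On the conditioning event, $\cos g_j=1$ for $j\in\mathcal J_0$. For $j\in\mathcal J_1$, it equals $\cos\beta\bar X$ of the large box.

**Step 1: $\psi(\ell_0)\ge c$ for some $\ell_0\asymp1/\varepsilon$.** Take a box of physical side $t^{-1/2}$, with $t$ a large constant, and work under $p_t$. By oddness, Proposition 2 and Corollary 4, $\tilde a_t(x)=O(\kappa_t)$ and $\hat a_t(x)=O(\kappa_t^2)$ in $L^2$.

Let $\varphi=\Gamma_th$ and let $u$ be its spatial mean. The derivative of $\log p_t$ along the constant $t$ is $t\int\tilde a_t$. Integration by parts in this direction gives $\mathbb E\cos\beta(\varphi_x+u)=O(\kappa_t)$. It also gives
$$\mathbb E\cos\beta u=-\frac t\beta\int\mathbb E[\tilde a_t\sin\beta u]=\int z_t\,\mathbb E[\sin\beta\varphi_x\sin\beta u]\,dx+O(\kappa_t^2).$$
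Gaussian domination gives $\mathbb E\cos\beta(\varphi_x-u)\ge c$. Hence $\mathbb E\cos\beta u\ge c\kappa_t-C\kappa_t^2$.

Since $u$ is $X_0$ plus independent noise, $\langle\cos\beta X_0\rangle\ge c$. Lemma 1(b), with $f=\beta X_0$ and $g=\beta(\bar X-X_0)$, gives $\psi(\ell_0)\ge c$.

If $\varepsilon$ is bounded below, any fixed $\ell_0$ works, by positivity of the expansion in $z$. So we may assume that $\ell_0$ exceeds any given constant.

**Step 2: charges lower $\sigma$.** Take $J=\ell$ and
$$F=\sum_B(X_{B,1}-X_{B,2})+\sum_{e\text{ horizontal}}S_e .$$
On the conditioning event, $F/K$ is $X_1-X_2$ of the large box. Similarly, $X_1-X_0$ of the large box is $K^{-2}\sum_B(X_{B,1}-X_{B,0})$ plus the terms of $F$ with coefficients in $[0,1/K]$. Comparison with $\pi$ gives
$$\sigma(K\ell)\le\sigma(\ell),\qquad v(K\ell)\le2\sigma(\ell)+2K^{-2}.\tag{4.2}$$

We claim that for $\eta_0,\sigma_0>0$ there are $K'$ and $c'>0$ such that
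$$\eta(\ell)>\eta_0\text{ and }\sigma(\ell)\ge\sigma_0\quad\Longrightarrow\quad\sigma(K'\ell)\le\sigma(\ell)-c'.\tag{4.3}$$
For $j\in\mathcal J_0$, tilting $\pi$ by $e^{\cos g_j}$ does not change the conditioned measure. Expand the exponential in the functions $\cos kg_j$. By Lemma 1(a), the tilt lowers $\langle F^2\rangle$ by at least $-e^{-1}\operatorname{Cov}_\pi(F^2,\cos g_j)$.

Let $F_i$ and $g_i$ be the parts of $F$ and $g_j$ belonging to the box or spring $i$. Put $N_i(u)=-\log\hat\pi(g_i+uF_i)$. Differentiating twice at $u=0$ gives
$$-\operatorname{Cov}_\pi(F^2,\cos g_j)=\hat\pi(g_j)\Big[\Big(\sum_iN_i'\Big)^2+\sum_i(\operatorname{Var}F_i-N_i'')\Big].\tag{4.4}$$
Terms with $g_i=0$ vanish.

Choose $q$ of charge $n\ne0$ with $\Psi(q)\ge\eta_0e^{|q|}$; in particular $|q|\le\log(1/\eta_0)$. Give one box the outflow $q$. Within a bounded neighbourhood, spread this flux over $k$ horizontal rows, each carrying $u=n\beta/k$. Continue for $d$ boxes, then collect the flux into a box with outflow $-q$. All other boxes are neutral.

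One box and one spring in a row contribute $u\sigma(\ell)+O(u^3)$ to $\sum N_i'$. So for a large fixed $k$,
$$\Big|\sum N_i'\Big|\ge d\beta\sigma_0/2-C'.$$
The second sum in (4.4) is $O(d)$. Choose $d$ so that the bracket is at least $1$. By (4.1), $\hat\pi(g_j)$ is bounded below. This proves (4.3).

**Step 3: without charges, $\psi$ grows.** For each $B$ in the central square of side $K/2$, there is $j^B\in\mathcal J_1$ with the following properties. It sends $\beta/4$ through each side of $B$, all other boxes are neutral, and
$$\sum_e(j_e^B)^2\le\frac{\beta^2}{2\pi}\log K+C.$$
To build it, take the gradient of the potential kernel of $\mathbb Z^2$. Then correct the boundary flux by a flow of size $O(1/K)$ in an outer annulus. By (4.1),
$$\hat\pi(g_{j^B})\ge cK^{-\Delta(1+1/J)}\psi(\ell).\tag{4.5}$$
Lemma 1(a) gives $\psi(K\ell)\ge\hat\pi(g_{j^B})$. So in all cases $\psi(K\ell)\ge c_K\psi(\ell)$.

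By Poisson summation, $\langle\cos\beta\bar X\rangle$ in the spring model equals
$$\int_{\mathcal J_1}\hat\pi(g_j)\,dj\Big/\int_{\mathcal J_0}\hat\pi(g_j)\,dj .$$
Let $Z_{\mathbf n}$ be the part of the denominator with box charges $\mathbf n=(n_B)$. The ratio $Z_{\mathbf n}/Z_0$ is the expectation of a cosine given that $\Omega$ is curl-free, so it is at most $1$. In the numerator keep only the flows $j^B+j$ with $j\in\mathcal J_0$ divergence-free. Lemma 1(b) gives
$$\psi(K\ell)\ge\frac{\sum_B\hat\pi(g_{j^B})}{\sum_{\mathbf n}Z_{\mathbf n}/Z_0}.\tag{4.6}$$

Fix $J$ with $\Delta(1+1/J)<2$. We have $Z_0\ge c_K$ by (4.1), and $\sum_{\mathbf n\ne0}Z_{\mathbf n}\le C_K\eta(\ell)$. Hence
$$\psi(K\ell)\ge\frac{cK^{2-\Delta(1+1/J)}}{1+C_K\eta(\ell)}\,\psi(\ell).$$
Fix $K$ large and then $\eta_0$ small. Then $\eta(\ell)\le\eta_0$ implies $\psi(K\ell)\ge2\psi(\ell)$.

**Step 4: $\sigma$ and $v$ tend to zero.** Follow the scales $K^i\ell_0$ while $\sigma\ge\sigma_0$. By (4.2) and (4.3), only boundedly many of them have $\eta>\eta_0$. At these scales $\psi$ loses a bounded factor, and at all others it doubles. Since $\psi(\ell_0)\ge c$ and $\psi\le1$, the number of scales is bounded in terms of $\sigma_0$. With (4.2), this shows that $\sigma(\ell),v(\ell)\to0$ uniformly as $\ell/\ell_0\to\infty$.

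**Step 5: $\psi$ comes close to one.** We weaken the model once more. In each box replace $\cos\beta\phi$ by $\cos(\beta\phi+\theta_B)$, where the angle $\theta_B$ has weight $e^{p\cos\theta_B}$. The original model is $p=\infty$, so Lemma 1 applies. For $q$ of charge $n$, this multiplies $\Psi(q)$ by the Bessel ratio $c_n=I_n(p)/I_0(p)$. For $p\le1$ we have $c_n\le p^{|n|}$ and $c_1\ge p/3$. Note also that
$$\Psi(q)=\langle\cos n\beta\bar X\rangle+O(|q|\sqrt v).$$

First take $J=4$ and $p=1/K$ in (4.6), with $v$ small in terms of $K$. The neutral boxes now contribute a factor of at least $1/2$. So the numerator is at least $cK^{1-\Delta/4}\psi(\ell)$.

In the denominator, the terms with no $|n_B|=1$ sum to at most $(1+Cp^2)^{K^2}\le C$. The other terms sum to at most $C_K(\psi+\sqrt v)$. For a large fixed $K$, it follows that $\psi$ doubles whenever $\psi$ and $v$ are below a constant $c_1$. Start at any scale beyond which $v$ is as small as we wish. After boundedly many steps we reach a scale with $\psi\ge c_1$.

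At that scale take $p=1$. Let $\rho$ be the density of $\beta\bar X$ modulo $2\pi$ in the weakened box. It is uniformly Lipschitz and has nonnegative Fourier coefficients, so $\rho(0)-\rho(\theta)\ge c(1-\cos\theta)$. Therefore
$$\int\rho^{K^2}\cos\theta\,d\theta\Big/\int\rho^{K^2}d\theta\longrightarrow1$$
uniformly as $K\to\infty$. Fix $K$, let $v\to0$, and then let $J\to\infty$. The difference between this ratio and the spring-model value of $\langle\cos\beta\bar X\rangle$ tends to zero, uniformly by compactness. So choosing $K$, then $J$, then the bound on $v$ makes $\psi(K\ell)$ as close to $1$ as we wish. ∎

## 5. Localization

**Proposition 6.** On the $L\times L$ and $L\times2L$ tori, with $L\ge C$ dyadic, $\mathbb Ee^{\phi(f)}\le C$ whenever $\|f\|_{-1}\le c$.

*Proof.* Cut the torus into boxes given by Proposition 5, with $N\asymp L$ boxes along the shorter side. We first study the spring model.

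Write the field in $B$ as $bn_B$ plus a representative with $|X_{B,0}|\le b/2$. Let $|X_B|$ be the largest absolute value of its five averages. In an isolated box, $|X_B|\to0$ in probability as $\delta\to0$, with uniformly bounded exponential moments. With $m=\nabla n$, the edge weights are
$$\exp\big(-\tfrac J2(bm_e+X_{B',e}-X_{B,e})^2\big)=(1-\delta')\,\mathbf 1\{m_e=0,\ |X_B|,|X_{B'}|\le r\}+\mathsf w_e .$$
The remainder $\mathsf w_e$ is nonnegative if $2Jr^2\le\delta'$. Choose $\delta'$ small, then $J$ large, then $r$, then $\delta$. This makes
$$\varkappa=\Big\|\sum_{m_e}\mathsf w_e\,e^{|m_e|+|X_B|+|X_{B'}|}\Big\|_{L^4(\pi)}$$
as small as we wish.

Expand the product over edges, and call $e$ open if it carries $\mathsf w_e$. Two edges are adjacent if they share an endpoint or a face. An open component with fewer than $N/10$ edges is a *small polymer*. The union of all other components is the *large polymer*. A polymer $\gamma$ includes its variables $m$ and $X$. Put
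$$S_\gamma=\sum_{e\in\gamma}(|m_e|+|X_B|+|X_{B'}|).$$

The restriction of $m$ to a polymer is the gradient of an integer function $n_\gamma$. For small $\gamma$ we take $n_\gamma=0$ outside a square $Q_\gamma\supset\gamma$ of side $O(|\gamma|)$. For the large polymer we take $n_\gamma$ with median zero. Let $u_\gamma$ be $bn_\gamma$ plus the variables $X_{B,0}$ of the boxes that $\gamma$ touches. The planar Sobolev inequality gives $\|u_\gamma\|_{\ell^2}\le CS_\gamma$.

Up to a global multiple of $b$, the field of box averages equals
$$u=\sum_\gamma u_\gamma+(X_{B,0})_{B\text{ untouched}} .$$
Given the polymers, the untouched variables are independent, bounded and symmetric. Changing the sign of $(m,X)$ on one small polymer preserves the weight. So for $\|f\|_{\ell^2}\le c$,
$$\mathbb Ee^{u\cdot f}\le C\,\mathbb E\prod_\gamma(1+k_\gamma).$$
Here $k_\gamma=\cosh(u_\gamma\cdot f)-1\le C\|f\mathbf 1_{Q_\gamma}\|^2_{\ell^2}e^{S_\gamma}$ for small $\gamma$, and $k_\gamma=e^{S_\gamma}$ for the large polymer.

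Deleting polymers leaves a valid configuration. So the probability that given polymers occur is at most the product of their relative weights. By Hölder's inequality over four matchings, the relative weight of a given edge set, integrated against $e^{S_\gamma}$, is at most $(C\varkappa)^{|\gamma|}$. Expanding the product gives
$$\mathbb E\prod_\gamma(1+k_\gamma)\le\exp\Big(C\|f\|^2_{\ell^2}\sum_kk^2(C\varkappa)^k+CN^2(C\varkappa)^{N/10}\Big)\le C.\tag{5.1}$$
For $f$ of mean zero, Lemma 1 transfers the bound on $\mathbb Ee^{u\cdot f}$ to the true model.

For the constant mode, take $\vartheta=cN\ge1$. By (5.1), $\mathbb Ee^{2\vartheta|\bar\phi|}\le C$ in the spring model. Add $3\vartheta\bar\phi^2/2b$ to the energy of both models, now regarded on $\mathbb R^\Lambda$. With $u_k=\bar\phi+kb$, the expectation of $\cosh\vartheta\bar\phi$ becomes
$$\mathbb E\sum_k\cosh(\vartheta u_k)e^{-3\vartheta u_k^2/2b}\Big/\mathbb E\sum_ke^{-3\vartheta u_k^2/2b}.$$
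This ratio lies between $c\,\mathbb Ee^{\vartheta|\bar\phi|/4}$ and $C\,\mathbb Ee^{2\vartheta|\bar\phi|}/\mathbb Ee^{-\vartheta|\bar\phi|}$. By Lemma 1 it is smaller in the true model. Hence $\mathbb Ee^{\vartheta|\bar\phi|/4}\le C$ there.

Finally, split a general $f$ spectrally at $A=1$. Split the low part into its mean, a box-constant part of mean zero, and a part of mean zero in each box. Gaussian domination handles the high part and the last part. Hölder's inequality combines the four bounds. ∎

## 6. Distant columns are nearly independent

**Proposition 7.** On the $L\times2L$ torus, consider the columns $\{x_1=0\}$ and $\{x_1=L/2\}$, each modulo a shift by $b$. As the dyadic $L$ tends to infinity, their joint law approaches the product of its marginals in total variation, uniformly in $\varepsilon$.

### 6.1 Locality and domination

For $t\ge\max(T,\varepsilon^{-2})$ and $T$ large, the single-site potential of $\mu_{t,h}$ has second derivative at least $t/2$. By the random walk representation [HS], covariances then lie between $0$ and those of the Gaussian field with mass term $t/2$. This also holds with some values pinned.

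With Proposition 2, we get $\|G_t\|_{\rm op}\le C/t$ for all $t\ge T$. For $t\in\{T,2T\}$ we also get
$$0\le G_t(x,y)\le\bar G(x,y):=C(|x-y|+\varepsilon)^{-1/2}e^{-c|x-y|}.\tag{6.1}$$
For a set $U$, write $\Pi^U_x=\mu(\phi_x\mid\phi_U)-a(x)$.

**Lemma 8.** If $t\ge T$ and $d=\operatorname{dist}(x,U)\ge2$, then $\|\Pi_x^U\|_{L^2(\mu_{t,h})}\le Ct^{-1}e^{-cd}$.

*Proof.* Let $S(t,d)$ be the supremum of this norm over $h$ and over $x$ at distance at least $d$ from $U$.

For $t\ge\varepsilon^{-2}$, the partial derivatives of $\Pi_x^U$ are nonnegative. Their sum is at most the probability that the killed walk from $x$ reaches $U$. The Brascamp–Lieb inequality then gives $S(t,d)\le C(1+\varepsilon^2t/8)^{-d/\varepsilon}$, which suffices.

For $t<\varepsilon^{-2}$, put $t'=\min(2t,\varepsilon^{-2})$. Let $F(\phi_U)$ have variance $1$, and put $u_r(y)=\mathbb E_t|I^F_r(y)|$. Then $\|u_r\|_2\le Ct^{-1/2}$. Let $\hat G$ be the common bound on $G_r$, $t\le r\le t'$, given by Proposition 2. By (2.2) and Gronwall's inequality, $u_t\le e^{t\hat G}u_{t'}$.

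The rows of $e^{t\hat G}$ have bounded sums. Beyond distance $\delta$ they have $L^2$ norm at most $C\sqrt te^{-c\sqrt t\delta}$. Hence
$$S(t,d)\le C\,S(t',d-\delta)+Ce^{-c\sqrt t\delta}.$$
Iterate with $\delta_k=2^{-k/4}d/20$ until the scale reaches $\varepsilon^{-2}$. The errors, and the final term $\varepsilon^{-C}e^{-cd/\varepsilon}$, sum to at most $Ce^{-c\sqrt td}$. ∎

Put $\varrho(x)=\operatorname{dist}(x_1,L\mathbb Z)/L$. A *cut* $\Sigma$ is a level set of $\varrho$, and it separates the torus into two sides. With $d(x)=\operatorname{dist}(x,\Sigma)$, put
$$g_\Sigma=C_1(d+\varepsilon)^{-1/4}e^{-c_1d},$$
where $C_1$ is large and $c_1$ is small.

**Lemma 9.** Consider $\mu_{\tau,h}$ with $\tau\le T$.

(a) If $0\le\nabla F\le f$, then $I^F\le\bar Gf+T\bar G(\mathbf 1_{\tau<T}I^F)$.

(b) Let $|F|\le1$ depend on the field on one side of $\Sigma$, at distance at least $2$ from it. Then $|I^F|\le2T\,Gg_\Sigma+g_\Sigma$ on the other side.

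*Proof.* (a) Observe $Y$ with precision $T-\tau$. Then
$$I^F(x)=\mathbb EI^F_T(x)+\operatorname{Cov}(\mu_T(F),a_T(x)).$$
The first term is at most $\bar Gf(x)$. By FKG for $Y$, the second is at most $\operatorname{Cov}(F,Y(\bar G(x,\cdot)))=\bar G((T-\tau)I^F)(x)$.

(b) Observe $Y$ with precision $2T-\tau$. Write $g=g_\Sigma$, $a=a_{2T}$ and $\Theta_\pm=Y(g)\pm\mu_{2T}(F)$. Let $O$ be the other side, and take $x\in O$. By Lemma 8, $|I_{2T}^F(x)|\le g(x)/2$. Also $\bar G(x,y)\le g(x)g(y)$ for $y\notin O$.

Let $s_x^2=\operatorname{Var}(a(x)\mid Y_O)$. FKG gives $s_x^2\le g(x)\operatorname{Cov}(Y(g),a(x)\mid Y_O)$. Therefore
$$\operatorname{Cov}(\Theta_\pm,a(x)\mid Y_O)\ge s_x^2/g(x)-s_x\ge-g(x)/4 .$$
By (2.1), the derivative of $\mathbb E[\Theta_\pm\mid Y_O]$ in $Y(x)$ is this covariance plus $\mathbb E[\nabla\Theta_\pm(x)\mid Y_O]$, and the latter is at least $g(x)/2$. So $\mathbb E[\Theta_\pm\mid Y_O]$ is increasing.

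FKG and the law of total covariance now give $\operatorname{Cov}(\Theta_\pm,a(x))\ge-g(x)/4$. Since $\operatorname{Cov}(Y(g),a(x))\le2T\,Gg(x)$, the claim follows. ∎

Taking $F=\phi_y$ in (a) gives the first inequality below. Using it twice, and its transpose twice, gives the second:
$$G\le\bar G+T\bar G\,\mathbf 1_{\tau<T}\,G,\qquad G(x,y)\le\bar G(x,y)+C(1+\operatorname{Var}\phi(1)).\tag{6.2}$$

### 6.2 Selecting the well

FKG is not available for $\mathbb P$ because of the restriction on $\bar\phi$. We restore it with an observation that reveals the well and almost nothing else. Put
$$U=\{\varrho=0\},\qquad V=\{\varrho\ge0.45\},\qquad\tau_0=L^{-3/2}\mathbf 1_V .$$
Observe $Y$ with precision $\tau_0$. Choose the representative of the pair $(\phi,Y)$ for which the mean of $Y/\tau_0$ over $V$ lies in $(-b/2,b/2]$. The posterior is then exactly $\mu_0:=\mu_{\tau_0,Y}$.

The noise in this mean has variance $O(L^{-1/2})$. By Proposition 6, the difference between the old and new representatives therefore has all moments $O(L^{-k})$, for every $k$. In either representative,
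$$\|\phi(f)\|_{L^p}\le C_p\|f\|_{-1}.\tag{6.3}$$
Let $H=\phi(1)/L$. Let $Q$ range over the unit squares, and put $\phi_Q=\int_Q\phi$.

**Lemma 10.** (a) In the old representative, $Y$ and a second such observation $Y'$ are asymptotically independent in total variation.

(b) $L^{-1}\sum_Q\operatorname{Cov}_0(H,\phi_Q)^2\to0$ in probability.

*Proof.* Expand in the eigenbasis of $A$ and use (6.3). The $L^p$ norm of $\|\mathbf 1_V\phi\|_{-1}^2$ is at most $C_p\operatorname{Tr}(A+1)^{-2}\le C_pL^2$. So the event $\mathcal G=\{\|\tau_0\phi\|_{-1}\le L^{-1/4}\}$ fails with probability $O(L^{-k})$ for every $k$.

Let $\mathbb Q$ be the law of pure noise. For a function $Z(\phi)$ put
$$N_Z(Y)=\mathbb E\big[Z\mathbf 1_{\mathcal G}\,e^{\phi(Y)-(\phi,\tau_0\phi)/2}\big].$$
With primes denoting an independent copy,
$$\mathbb E_{\mathbb Q}N_Z^2=\mathbb E\big[ZZ'\mathbf 1_{\mathcal G}\mathbf 1_{\mathcal G'}e^{(\phi,\tau_0\phi')}\big].$$
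By Proposition 6, $\mathbf 1_{\mathcal G'}(e^{(\phi,\tau_0\phi')}-1)\to0$ in $L^2$. Thus $N_1\to1$ in $L^2(\mathbb Q)$, and the law of $Y$ approaches $\mathbb Q$. The same computation for $(Y,Y')$ has $2\tau_0$ in the exponent and proves (a).

Now take $Z_Q=H^i\phi_Q$ with $i\in\{0,1\}$. By (6.3) and duality, $\sum_Q(\mathbb EZ_Q\mathbf 1_{\mathcal G})^2\le C$. Conditioning on one copy gives $\|\sum_QZ_QZ_Q'\|_{L^2}\le CL$. Hence $\sum_Q\mathbb E_{\mathbb Q}N_{Z_Q}^2=o(L)$.

The ratio $N_Z/N_1$ is the $\mu_0$-expectation of $Z$ given $\mathcal G$ and $|\bar\phi|\le b/2$. Removing this conditioning costs $O(L^{-k})$ in probability. So $\sum_Q\mu_0(Z_Q)^2=o(L)$ in probability. Since $\mu_0(H)$ is tight, (b) follows. ∎

### 6.3 The sharp-threshold step

Put
$$H_1=L^{-1}\int_{\varrho\le0.15}\phi,\qquad H_2=L^{-1}\int_{\varrho\ge0.35}\phi,\qquad\mathcal M=\{0.2\le\varrho\le0.3\}.$$
Localization gives only $\operatorname{Cov}_0(H_1,H_2)=O(1)$. We improve this by the principle of Kahn, Kalai and Linial [KKL]: a function with bounded total influence and small individual influences is nearly constant. See [GG] for monotonic measures and [CL] for the semigroup argument.

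**Lemma 11.** $\mathbb E\operatorname{Cov}_0(H_1,H_2)\to0$.

*Proof.* By (6.3), convergence in probability suffices. We may therefore fix a sequence of values of $Y$ along which Lemma 10(b) holds and the fourth $\mu_0$-moments of $H,H_1,H_2$ are bounded. Constants may depend on this bound.

Let $F$ be $H_2$ truncated to $[-M,M]$. Replacing $H_2$ by $F$ changes the covariance by $O(1/M)$. Take a cut $\Sigma\subset\mathcal M$ at an integer position. Let $S$ be the union of the unit squares within distance $w$ of $\Sigma$. Run (2.2) with $\tau_t=\tau_0+t\mathbf 1_S$ for $0\le t\le T$. In this proof, subscripts refer to this time. With $f=\mu_T(F)$,
$$\operatorname{Cov}_0(H_1,F)\le\mathbb E\operatorname{Cov}_T(H_1,F)+C\sqrt{\operatorname{Var}f}.\tag{6.4}$$

*The first term.* Apply Lemma 9(b) to $F/M$, and then Lemma 9(a) to $H_1$. Since $\mathbb EI_T^{H_1}\le I_0^H$, this term is at most
$$CM\big(e^{-cL}+(\mathbf 1_{S^c}\bar Gg_\Sigma,\,I_0^H)\big).$$
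The average of $\mathbf 1_{S^c}\bar Gg_\Sigma$ over cuts is at most $Ce^{-cw}/L$, and $\int I_0^H=L\operatorname{Var}_0H$. So the average of this bound over cuts is at most $CMe^{-cw}+o(1)$.

*The second term.* Let $D_t$ be the derivative of $f$ with respect to $h_t$, with the later noise fixed. On $S$ it is the Malliavin derivative of $f$. It solves
$$D_t=I_T^F+\int_t^TG_r\mathbf 1_SD_r\,dr .$$
Thus $0\le D_t\le D_0$, and $\mathbb ED_0=I_0^F\le I_0^H$. Lemma 9(a) and (6.2) give $D_0\le\bar G(L^{-1}+2TD_0)$. Consequently
$$\mathbb E\|D\|_{L^2([0,T]\times Q)}\le\iota_Q:=C\sum_{Q'}e^{-c\operatorname{dist}(Q,Q')}\big(L^{-1}+\operatorname{Cov}_0(H,\phi_{Q'})\big).$$
The numbers $\iota_Q$ do not depend on the cut. They satisfy $\sum\iota_Q\le CL$ and $\sum\iota_Q^2=o(L)$. By Markov's inequality we can choose a cut for which the first term of (6.4) is at most $CMe^{-cw}+o(1)$, and
$$\sum_{Q\subset S}\iota_Q\le Cw,\qquad\max_{Q\subset S}\iota_Q\to0 .$$

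Let $\mathsf P_s$ be the Ornstein–Uhlenbeck semigroup of the driving noise. Let $D_Q$ be the Malliavin derivative on $[0,T]\times Q$. Then
$$\operatorname{Var}f=4\int_0^\infty\sum_{Q\subset S}\mathbb E\|D_Q\mathsf P_{2s}f\|^2\,ds,\qquad D_Q\mathsf P_{2s}f=e^{-s}\mathsf P_sD_Q\mathsf P_sf .$$
The norm $\|D_Q\mathsf P_sf\|$ is at most $M/\sqrt s$ and has mean at most $\iota_Q$. Hypercontractivity of $\mathsf P_s$ from $L^{1+e^{-2s}}$ to $L^2$ gives
$$\operatorname{Var}f\le4\int_0^\infty e^{-2s}(1+M/\sqrt s)\sum_{Q\subset S}\iota_Q^{1+\tanh s}\,ds .$$
This tends to zero by dominated convergence. Now let $w\to\infty$, and then $M\to\infty$. ∎

### 6.4 Proof of Proposition 7

Let $\mathcal K$ be continuous with $|\mathcal K|\le1$. Starting from $\mu_0$, raise $\tau$ to infinity and follow the mean of $(\mu\otimes\mu)[\mathcal K(\phi_U,\phi'_V)]$. It starts at the expectation of $\mathcal K$ under the product of the marginals of $\mu_0$. It ends at the expectation under their joint law. By (2.2), its derivative is the mean of
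$$(\mu\otimes\mu)\Big[\mathcal K\int\dot\tau(x)\,\Pi_x^U(\phi)\,\Pi_x^V(\phi')\,dx\Big].\tag{6.5}$$
By Cauchy–Schwarz, the part of (6.5) coming from a region $O$ is at most
$$\|\dot\tau\|_\infty\|G\|_{\rm op}^{1/2}\Big(\int_O\mu\big((\Pi_x^V)^2\big)dx\Big)^{1/2},\tag{6.6}$$
and likewise with $U$ in place of $V$.

We raise $\tau$ in three stages, with bounds that do not depend on $\mathcal K$. By (6.2) and (6.3), while $\tau\le T$ the operator norm and the row norms of $G$ have all moments polynomial in $L$.

*Stage 1: raise $\tau$ to $T$ on $\mathcal M$.* Average Lemma 9(b) over the cuts with $0.05\le\varrho\le0.1$. For $x\in\mathcal M$ this gives
$$\mu|\Pi_x^U|\le CI^{H_1}(x)+Ce^{-cL}(1+G1(x)).$$
The cuts with $0.38\le\varrho\le0.42$ give the same bound for $V$ and $H_2$. By (2.2) and FKG, this stage contributes at most $C\,\mathbb E\operatorname{Cov}_0(H_1,H_2)+Ce^{-cL}$ on average over $Y$. This tends to zero by Lemma 11.

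*Stage 2: raise $\tau$ to $T$ elsewhere.* Let $\varrho(x)<0.2$, and take the cut $\varrho=1/4$. Since $\tau=T$ on $\mathcal M$, (6.2) gives
$$Gg_\Sigma\le\bar Gg_\Sigma+TG\,\mathbf 1_{\mathcal M^c}\bar Gg_\Sigma .$$
So Lemma 9(b) gives $\mathbb E|\Pi_x^V|\le Ce^{-cL}$.

We upgrade this to $L^2$. Given $\phi_V$ and the present observations, $\Pi_x^V$ is the conditional expectation of
$$(a_T(x)-a_\tau(x))+\Pi^V_{x,T},$$
where the subscript $T$ refers to the end of the stage. The last term is $O(e^{-cL})$ in $L^2$ by Lemma 8. The first is $O(L^C)$ in $L^4$ by Burkholder's inequality. Interpolation between $L^1$ and $L^4$ gives $\mathbb E(\Pi_x^V)^2\le Ce^{-cL}$.

The same bound holds for $\Pi_x^U$ when $\varrho(x)>0.3$. By (6.6), this stage contributes $O(e^{-cL})$.

*Stage 3: raise $\tau=t$ to infinity.* Every point is at distance at least $cL$ from $U$ or from $V$. Lemma 8 and (6.6) give the bound $Ce^{-cL}\int_T^\infty t^{-3/2}dt$.

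Thus $\phi_U$ and $\phi_V$ are asymptotically independent given $Y$. Let $\mathsf k(\phi_V)$ and $\mathsf k_0(Y)$ be the conditional laws of $\phi_U$ modulo $b$, given $\phi_V$ and given $Y$ modulo their shifts. We have shown that
$$\mathbb E\|\mathsf k(\phi_V)-\mathsf k_0(Y)\|_{\rm TV}\to0 .$$
The same holds for $Y'$, so $\mathsf k_0(Y)$ and $\mathsf k_0(Y')$ are close. By Lemma 10(a) they are nearly independent, hence nearly deterministic. Then $\mathsf k(\phi_V)$ is nearly deterministic too, which is the claim. ∎

## 7. The gap on the lattice

We use the torus-doubling argument from the recent proof of the Haldane gap, as presented in [Gr, Lu]. Lengths are again counted in lattice steps.

On the $m\times n$ torus, allow $\phi$ to increase by a multiple of $b$ around each cycle. Let $Z(m,n)=Z(n,m)$ be the partition function summed over these windings. The state of a column is $(\phi,w)\in(\mathbb R^n/b\mathbb Z\mathbf 1)\times\mathbb Z$, where $w$ is its winding. If $\mathcal U$ is the energy of a column, then $Z(m,n)=\operatorname{Tr}\mathsf T_n^m$, with
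$$\mathsf T_n(\phi,w;\phi',w')=\delta_{ww'}\,e^{-\mathcal U(\phi,w)/2}\sum_{k\in\mathbb Z}e^{-|\phi-\phi'-kb|^2/2}\,e^{-\mathcal U(\phi',w)/2}.$$
This operator is positive and trace class. Let $\lambda_0\ge\lambda_1\ge\cdots$ be its eigenvalues, and put
$$\delta(m,n)=\log\sum_i(\lambda_i/\lambda_0)^m,\qquad D(m,n)=2\log Z(m,n)-\log Z(2m,n).$$
Since $D(m,n)=2\delta(m,n)-\delta(2m,n)$, we have $\delta\le D\le2\delta$. Also
$$D(2m,n)\le C\,D(m,n)^2\quad\text{if }D(m,n)\le1.\tag{7.1}$$
Computing $4\log Z(m,n)-\log Z(2m,2n)$ in two ways gives
$$D(m,2n)\le2D(m,n)+D(n,2m).\tag{7.2}$$
Put $u(n)=D(n,2n)$, and suppose it is small. Then $D(n,4n)\le2u(n)+Cu(n)^2$, and therefore
$$u(2n)\le Cu(n)^2.\tag{7.3}$$

We now show that $u(L/\varepsilon)\to0$ as $L\to\infty$. Put $n=L/\varepsilon$. Cut the $n\times2n$ torus into two free boxes, and give each removed edge an independent standard Gaussian gradient. As in Section 4, the model with windings is a conditioning of this product. Apply Lemma 1 to the sums of all horizontal gradients and of all vertical gradients. The windings then have variance at most $C\sigma(n)$, which tends to zero. So Proposition 7 also holds with windings.

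The joint density of the two columns is $p(\xi,\xi')=\mathsf T^{n/2}(\xi,\xi')^2/Z$. Hence
$$e^{-\delta(n,2n)/2}=\lambda_0^{n/2}Z^{-1/2}\ge\iint\sqrt{p(\xi,\xi')p(\xi)p(\xi')}\longrightarrow1 .$$
By (7.3), there is a dyadic $n_0\le C/\varepsilon$ such that
$$\delta(n,2n)\le e^{-n/n_0}\quad\text{for all dyadic }n\ge n_0.\tag{7.4}$$

**Other shapes.** Let $m,n\gg n_0$ have bounded ratio. Repeated use of (7.2) gives $\delta(m,n)\to0$ when both are dyadic. By monotonicity in $m$, this holds for every $m$. So for dyadic $n$,
$$D(n,m)=m\,\big(2\log\lambda_0(n)-\log\lambda_0(2n)\big)+o(1).$$
The left side is $o(1)$ at $m=n$, hence for every $m$. By monotonicity again, $\delta\to0$ for all sizes with bounded ratio.

**The infinite-volume limit.** Consider a bounded local function of the gradients. By the spectral decomposition, its torus expectation is within $O(\delta(\lfloor m/2\rfloor,n))$ of its expectation on the infinite cylinder. This remains true if the torus is closed with a translation, since translations fix the top eigenvector. That eigenvector has winding zero, by simplicity and the symmetry $w\mapsto-w$.

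Use this comparison alternately in the two directions. The errors are summable over dyadic scales by (7.4). Thus:

> (∗) The gradient laws on tori of bounded aspect ratio, twisted or not, converge to a single limit. The rate depends only on the size divided by $n_0$. Windings have vanishing probability.

By Proposition 6, the average of $\phi$ over a large square tends to zero in $L^2$, uniformly in the volume. So $\phi_x$ is an $L^2$ limit of linear functions of the gradients, which can be taken in any half-plane containing $x$. The fields therefore converge to a measure $\nu_z$.

The cylinder measures are reflection positive and satisfy (1.2) with $e^{-m}=\lambda_1/\lambda_0$. Both properties pass to $\nu_z$. By (7.4),
$$m(z)\ge1/n_0\ge cz^{1/\alpha}.$$
This proves Theorem A apart from the upper bound, which is proved at the end of Section 8.

## 8. The continuum limit

We regard lattice fields as piecewise constant functions.

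**Proposition 12.** Fix a square torus of side at least $1$. Take two sequences of square lattices in it, of any orientations, with meshes tending to $0$ and couplings tending to the same $\zeta$. For smooth $f$ of mean zero, the difference between the two values of $\mathbb Ee^{i\phi(f)}$ tends to zero.

*Proof.* Mark the second model with primes, and work on the common refinement of the two tilings. Fourier series give
$$\sup_x\|\Gamma_t(x,\cdot)-\Gamma'_t(x,\cdot)\|_2\to0,\qquad z_t-z_t'\to0,$$
locally uniformly in $t$. We always take the mesh limit first and omit the resulting $o(1)$ terms.

Let $(h_t)_{t\ge T}$ be the observation process of the first model. Put
$$d_t=a_t(h_t)-a'_t(h_t),\qquad\delta_t=\limsup\,\sup_x\|d_t(x)\|_{L^2}.$$
Since $d_T=\nabla\log(p_T/p_T')$, it suffices to show that $\delta_T=0$. Indeed, Corollary 4 applied to $\sqrt{p_T/p_T'}$ then gives closeness in total variation, and $\mathbb Ee^{ih_T(f)/T}=e^{-\|f\|^2/2T}\,\mathbb Ee^{i\phi(f)}$.

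By Itô's formula, the process $d_t$ has drift $-G_t'd_t$ and martingale part $\int(G_t-G_t')\,dB$. The row sums of $G_t$ and $G_t'$ are at most $(1+C\kappa_t)/t$. Hence, for $s\le t$,
$$\delta_s\le C\frac ts\,\delta_t,\qquad\int_t^{2t}\mathbb E\|(E_r-E_r')(x,\cdot)\|_2^2\,dr\le C\delta_{2t}^2.\tag{8.1}$$

*A Poincaré inequality.* Let $F(h_s)$ be periodic. Its derivative $D_u$ with respect to $h_u$ solves $-\partial_uD_u=G_uD_u$. Therefore
$$\|D_u\|_1\le C\frac su\|\nabla F\|_1,\qquad\|D_u\|_2\le\|\nabla F\|_2+Csu^{-1/2}\|\nabla F\|_1 .$$
Apply Corollary 4 to $h_T$ and the Gaussian Poincaré inequality to $B$. For an odd periodic field $F_x(h_s)$, this gives
$$\sup_x\|F_x\|_{L^2}\le C\sqrt{\log s}\;\mathcal N_s(\nabla F).\tag{8.2}$$
Here, writing $|M|(x,y)=\|M(x,y)\|_{L^2}$,
$$\mathcal N_s(M)=\sup_x\big(\sqrt s\,\||M|(x,\cdot)\|_2+s\,\||M|(x,\cdot)\|_1\big).$$
Apply (8.2) to $\hat a_t$ and $\hat a_t'$. Their definitions give $\delta_t\le C\kappa_t\delta_t+C\kappa_t^2\sqrt{\log t}$. So
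$$\delta_t\le C\kappa_t^2\sqrt{\log t}.\tag{8.3}$$

*One step.* Let $K=t^\theta$ with $\theta>0$ small, let $s=t/K^2\ge T$, and let $\lambda\ge\log^2t$. We claim that
$$\delta_s\le C\lambda^CK^{3\alpha/2}\delta^*,\qquad\delta^*=\delta_{2t}+e^{-c\lambda}.\tag{8.4}$$
If $K$ is bounded or $\lambda>K^{\alpha/10}$, this follows from (8.1).

Otherwise let $r$ be uniform in $[t,2t]$, and include it in the $L^2$ norms. Put
$$P=P_{s,r},\qquad M=E_r-E_r',\qquad F=P\,\mathbb E_s[\tilde a_r-\tilde a_r'].$$
Duhamel's formula gives $d_s=F+O(K^C\kappa_t\delta_{2t})$ in $L^2$. By (8.1) and the decay in Proposition 2, $\mathcal N_t(M)\le C\lambda\delta^*$.

The Jacobian $\partial h_r/\partial h_s$ differs from $P$ by a kernel that is bounded by a deterministic one with row and column sums $O(K^C\kappa_t)$. Hence
$$\mathcal N_s\big(\nabla F-P(\mathbb E_sM)P\big)\le K^C\kappa_t\lambda\delta^*.$$
We choose $\theta$ so that $K^C\kappa_t\le1$.

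Lemma 3(a), with $g=\tilde a_r(x)-\tilde a_r'(x)$, bounds the row sums of $\mathbb E_sM$. Lemma 3(b) then applies to this $L^2$-valued kernel, with
$$\rho_1=C\lambda\delta^*,\qquad\rho_0=CK^{-\Delta+\alpha/4}\lambda\delta^*.$$
The other three terms of $P(\mathbb E_sM)P$ have $\mathcal N_s$-norm at most $C\lambda\delta^*$ by Schur's test. Now (8.2) gives (8.4).

*Iteration.* Start from a large $t_0$ and fix $\lambda=\log^2t_0$. A bounded scale is reached after $O(\log\log t_0)$ steps. Since $\kappa_s^{3/2}=K^{3\alpha/2}\kappa_t^{3/2}$, (8.3) and (8.4) give
$$\delta_T\le\lambda^{C\log\log t_0}\big(\kappa_{t_0}^{1/2}+t_0^Ce^{-c\lambda}\big).$$
The right side tends to zero as $t_0\to\infty$. ∎

**Proof of Theorem B.**

*Convergence.* Rescaling by $1+O(\varepsilon)$, we may assume that $1/\varepsilon$ is an integer. Let $f\in C_c^\infty$ have mean zero. By (∗), the infinite-volume value of $\mathbb Ee^{i\phi(f)}$ is approximated on a large fixed torus, uniformly in $\varepsilon$. By Proposition 12, it converges as $\varepsilon\to0$.

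Such $f$ are dense in $L^2$, and Proposition 6 gives equicontinuity. So the fields converge in law. The exponential bound, translation and reflection invariance, reflection positivity, and (1.2) with some $m>0$ all pass to the limit. The dependence of the gap on $\zeta$ follows by scaling.

*Rotations.* The square torus with periods $L(3,4)$ and $L(-4,3)$ also has periods $L(25,0)$ and $L(7,1)$. It is therefore a twisted torus of bounded aspect ratio, and (∗) applies to it. On this torus, Proposition 12 compares $\varepsilon\mathbb Z^2$ with its rotation by $\arccos(3/5)$. So the limit is invariant under that rotation. The angle is an irrational multiple of $\pi$, so continuity gives all rotations.

*The limit is not Gaussian.* On a large torus, let $Q$ be a square of side $R$, and put $k=Tb\mathbf 1_Q$. Since $a_T(h+Tb)=a_T(h)+b$, (6.1) gives
$$a_T(h+k)-a_T(h)\ge b-Tb\,\bar G\mathbf 1_{Q^c}$$
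for every $h$. Pairing with $k$ and integrating along the segment from $h-k$ to $h$ yields
$$2\log p_T(h)-\log p_T(h+k)-\log p_T(h-k)\le T^2b^2(\mathbf 1_Q,\bar G\mathbf 1_{Q^c})\le CR .$$
Hence $p_T(h+k)+p_T(h-k)\ge2e^{-CR}p_T(h)$.

Let $Z$ be the mean of $h/T$ over $Q$ minus its mean over a disjoint translate of $Q$. Then $\operatorname{Var}Z\le CR^{-2}$. For large $R$, the last inequality therefore gives $\mathbb P(|Z|\ge b/2)\ge e^{-CR}$. Both bounds survive the infinite-volume and continuum limits. For a Gaussian field, this probability would be at most $2e^{-cR^2}$, which is a contradiction.

*The gap is finite.* If it were infinite, the two-point function would be supported at the origin. Its Fourier transform would be a polynomial bounded by $C/(1+|p|^2)$, hence zero. Then $\phi=0$, which was just excluded.

Finally, (1.2) passes to the limit along any sequence $z\to0$. So $\limsup_{z\to0}z^{-1/\alpha}m(z)\le m_\beta<\infty$. This completes the proofs of Theorems A and B. ∎

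## References

- [BBD] R. Bauerschmidt, T. Bodineau, B. Dagallier, *Stochastic dynamics and the Polchinski equation: an introduction*, Probab. Surv. 21 (2024).
- [Bh] D. Bhattacharya, *The marginal sine-Gordon field theory*, arXiv:2611.29024.
- [BL] H. Brascamp, E. Lieb, *On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems*, J. Funct. Anal. 22 (1976).
- [BMW] R. Bauerschmidt, S. Mason, C. Webb, *Twisted Dirac operators and fractional correlations of the massless sine-Gordon model at the free fermion point*, arXiv:2508.14806.
- [BRV] B. Bonnefont, H. Rajamäki, V. Vargas, *Probabilistic ultraviolet renormalization of the two-dimensional Sine-Gordon model*, arXiv:2610.32927.
- [BW] R. Bauerschmidt, C. Webb, *The Coleman correspondence at the free fermion point*, J. Eur. Math. Soc. 26 (2024).
- [CL] D. Cordero-Erausquin, M. Ledoux, *Hypercontractive measures, Talagrand's inequality, and influences*, Lecture Notes in Math. 2050 (2012).
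- [DL] L. D'Alimonte, P. Lammers, *Free energy analyticity of the disordered XY model and Debye screening in the 2D Coulomb gas*, arXiv:2603.28734.
- [El] R. Eldan, *Thin shell implies spectral gap up to polylog via a stochastic localization scheme*, Geom. Funct. Anal. 23 (2013).
- [FKG] C. Fortuin, P. Kasteleyn, J. Ginibre, *Correlation inequalities on some partially ordered sets*, Comm. Math. Phys. 22 (1971).
- [FP] J. Fröhlich, Y. M. Park, *Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems*, Comm. Math. Phys. 59 (1978).
- [GG] B. Graham, G. Grimmett, *Influence and sharp-threshold theorems for monotonic measures*, Ann. Probab. 34 (2006).
- [Gi] J. Ginibre, *General formulation of Griffiths' inequalities*, Comm. Math. Phys. 16 (1970).
- [GM] M. Gubinelli, S.-J. Meyer, *The FBSDE approach to sine-Gordon up to 6π*, arXiv:2401.13648.
- [Gr] T. Grover, *Extensions of the Haldane gap proof: higher dimensions, near degeneracy, fermions and tensor-network states*, arXiv:2611.07400.
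- [HS] B. Helffer, J. Sjöstrand, *On the correlation for Kac-like models in the convex case*, J. Stat. Phys. 74 (1994).
- [KKL] J. Kahn, G. Kalai, N. Linial, *The influence of variables on Boolean functions*, FOCS 1988.
- [La] P. Lammers, *A dichotomy theory for the height functions of the BKT transition*, arXiv:2211.14365.
- [Lu] S. Lu, *Bridging gaps with tensor networks: from the Haldane gap and beyond*, arXiv:2611.11049.
- [MK] D. Marchetti, A. Klein, *Power-law falloff in two-dimensional Coulomb gases at inverse temperature β > 8π*, J. Stat. Phys. 64 (1991).
- [OA] OpenAI, *BKT universality for height and planar spin fields*, preprint (2026), github.com/openai/math.
- [OS] K. Osterwalder, R. Schrader, *Axioms for Euclidean Green's functions II*, Comm. Math. Phys. 42 (1975).
- [Pe] J. Pelaič, *The subcritical finite-volume massive sine-Gordon model*, arXiv:2508.13778.
- [Ra] A. F. Radu, *Log-Sobolev inequality for the sine-Gordon model in the subcritical regime*, arXiv:2611.01403.
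- [RS] O. Regev, N. Stephens-Davidowitz, *An inequality for Gaussians on lattices*, SIAM J. Discrete Math. 31 (2017).
- [Ya] W.-S. Yang, *Debye screening for two-dimensional Coulomb systems at high temperatures*, J. Stat. Phys. 49 (1987).
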